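\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\Oo}{\mathcal O}
\newcommand{\bF}{\mathbf F}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bT}{\mathbf T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ov}{\overline}
\newcommand{\rb}{\overline\rho}
\newcommand{\Qp}{\overline{\mathbf Q}_p}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\len}{length}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
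\numberwithin{equation}{section}

\begin{document}
\title[Residually reducible Galois representations]{On the Fontaine--Mazur conjecture for residually reducible representations over imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an imaginary quadratic field and $p$ an odd prime. We prove the modularity of irreducible geometric representations $\rho:G_F\to\GL_2(\Qp)$ whose reduction has semi-simplification $\chi_1\oplus\chi_2$ with $\chi_2/\chi_1$ non-trivial on $G_{F(\zeta_p)}$, provided that at each place above $p$ they are either of weight two or ordinary of regular weight (Theorem \ref{main}). There is no hypothesis on Selmer groups, on tame ramification or on residual modularity. The cusp forms needed to start the lifting argument come from hypergeometric abelian varieties (Theorem \ref{seed}). We also prove a version over CM fields (Theorem \ref{mainCM}).
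\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be an imaginary quadratic field, $p$ an odd prime and $\rho:G_F\to\GL_2(\Qp)$ a continuous irreducible representation, unramified almost everywhere and de Rham above $p$. Suppose that the semi-simplified reduction of $\rho$ is $\chi_1\oplus\chi_2$, and put $\chi=\chi_2/\chi_1$. We prove that $\rho$ comes from a cuspidal automorphic representation of $\GL_2(\mathbf A_F)$ under two conditions: $\chi$ is non-trivial on $G_{F(\zeta_p)}$, and at each $v\mid p$ the representation $\rho$ either has Hodge--Tate weights $\{0,1\}$ or is ordinary with distinct weights.

This problem was studied by Berger and Klosin in \cite{BK09,BK13,BK15}. In \cite[Theorems 8.2 and 8.5]{BK15} the prime $p>3$ divides neither the discriminant nor the class number of $F$, the character $\chi$ is anticyclotomic and comes from an unramified Hecke character, and $\rho$ is crystalline with restricted tame ramification. Those theorems assume a Bloch--Kato bound and the finiteness of certain sets of deformations. They also assume either that a Selmer group has a projectively unique modular basis, or that it is killed by a uniformizer. We remove all of these conditions (Remark \ref{compare}).

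Over totally real fields the residually reducible case was treated by Skinner and Wiles \cite{SW}, Pan \cite{Pan}, and Dotto and Thorne \cite{DT}; see also \cite{Th}. Our condition on $\chi$ is the one in \cite{DT}. Over CM fields the lifting theorems of \cite{ACC,CN} require an irreducible residual representation. The modularity theorems for elliptic curves in \cite{CN,OA} concern compatible systems, whereas we are given a single $p$-adic representation.

There are two things to do. The first is to find a cusp form congruent to $\rho$. The congruences used in \cite{BK15} are confined to anticyclotomic characters. For a general $\chi$ one expects an Eisenstein congruence over $F$ to produce only a torsion class. We pass to a solvable extension over which $\chi$ is a Kummer character, and realize $1\oplus\chi$ in the torsion of a hypergeometric abelian variety, with prescribed reduction at each place above $p$. We then prove that this variety is modular by a chain of congruences which ends at a Legendre curve over $\bQ$. Such chains go back to Darmon \cite{Da}; see also \cite{GPR}. One link in our chain is residually reducible, and it is this link that lets us replace the parameter by a rational number.

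The second is a lifting theorem which applies to $\rho$ and to every link, including the links at the prime $2$ (Theorem \ref{lift}). Given two congruent representations, we solve a split embedding problem to obtain approximate one-parameter families through them which agree modulo $p$ and are irreducible there. After a solvable base change these become exact families for a patched Galois group. The method of Calegari and Geraghty \cite{CG} and Taylor's Ihara avoidance \cite{Ta} are then applied at the common point of characteristic $p$. The use of such points is due to \cite{SW}. Patched Galois groups appear in \cite{DT}, which also records Pan's observation that locally trivial points avoid normality hypotheses on local rings. The passage from approximate to exact families is modelled on \cite{FKP}.

We need local-global compatibility for torsion classes at Eisenstein ideals. Away from $p$ this is due to Hevesi \cite{He}. At $p$ the results of \cite{AHTW} hold up to bounded torsion, which does not suffice in characteristic $p$. We prove what we need by adapting the degree shifting of \cite{ACC,CN}, using interior cohomology as in \cite{AHTW}.

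We do not treat $p=2$, characters $\chi$ which are powers of the cyclotomic character, or non-ordinary representations of higher weight, and we make no integral $R=T$ statement. We work over CM fields throughout. The main theorems are stated in Section \ref{sec:main}.

\section{Deformation rings}\label{sec:def}

\subsection{Notation}
CM fields are totally imaginary. We use the normalizations of \cite{ACC}: Frobenius elements are geometric and the cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. In Sections \ref{sec:def}--\ref{sec:lift} the prime $p$ may be $2$. Let $E/\bQ_p$ be a sufficiently large finite extension, with integers $\Oo$, uniformizer $\varpi$ and residue field $\bF$. We write $G_v$ for a decomposition group and $\rb$ for the semi-simplified reduction of $\rho$. For each prime $p$ we fix $\iota:\Qp\cong\mathbf C$. We call $\rho$ \emph{modular} if $\rho\cong r_\iota(\pi)$ for a regular algebraic cuspidal $\pi$, and \emph{strongly irreducible} if it is irreducible on every open subgroup.

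By a \emph{solvable extension} we mean a tower of solvable Galois extensions of CM fields. A strongly irreducible representation is modular if and only if it becomes so over a solvable extension \cite[Proposition 6.5.13]{ACC}. We construct such extensions as $FL$, with $L/\bQ$ solvable and totally real, or imaginary quadratic. In the totally real case one can prescribe finitely many completions of $L$, and in both cases one can make $L$ linearly disjoint from a given number field \cite[Lemma 4.1.2]{CHT}.

\begin{definition}
Let $v\mid p$ and let $r:G_v\to\GL_2(\Qp)$ be de Rham with weights $h_{\tau,1}<h_{\tau,2}$. We say that $r$ has \emph{weight two} if $(h_{\tau,1},h_{\tau,2})=(0,1)$ for all $\tau$, and that $r$ is \emph{ordinary} if it contains a character with weights $h_{\tau,1}$. Its \emph{type} is (m) if it is not potentially crystalline, (o) if it is potentially crystalline and ordinary, and (n) otherwise.
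\end{definition}

These notions are insensitive to finite extensions of $F_v$.

\begin{definition}
We call $\rb:G_F\to\GL_2(\bF)$ \emph{generic} if there is a prime $\ell\equiv1\pmod{2p}$, split completely in $F$, such that for all $w\mid\ell$ the representation $\rb$ is unramified at $w$ and $\rb(\mathrm{Frob}_w)$ has distinct eigenvalues.
\end{definition}

There are then infinitely many such $\ell$. Put $F_\infty=F(\zeta_{p^\infty})$.

\begin{assumption}\label{ass}
The representation $\rb$ is generic and $\rb(G_{F_\infty})$ has no quotient of order $p$.
\end{assumption}

This is preserved on adjoining $\zeta_{2p}$. Once $\zeta_{2p}\in F$, it is preserved on passing to $F'=FL$ with $L$ linearly disjoint from the Galois closure of $F(\rb)$. For the second condition, note that $\rb(G_{F'_\infty})$ is normal of $p$-power index in $\rb(G_F)$, and so equals $\rb(G_{F_\infty})$.

\subsection{Local deformation rings}
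Suppose $\zeta_p\in F_v$, and let $R_v$ be the framed deformation ring of the trivial representation $G_v\to\GL_2(\bF)$. Determinants are not fixed. Put $f_v=[F_v:\bQ_p]$ if $v\mid p$ and $f_v=0$ otherwise. All closed subsets of $\Spec R_v$ are given the reduced structure.

If $v\mid p$, let $\cX_v$ be the closure of the semistable lifts of weight two. It is equidimensional of dimension $5+f_v$ by \cite{Ki08}. Given weights $h=(h_{\tau,i})$, put $\cX^h_v=\cX_v$ in weight two. Otherwise let $\cX_v^h$ be the closure of the ordinary semistable lifts with weights $h$.

If $v\nmid p$, let $\cX_v$ be the locus where inertia has characteristic polynomial $(X-1)^2$. For $p$ odd we fix a character $\zeta_v$ of order $p$ of $\Oo_{F_v}^\times$, viewed also as a character of inertia, and define $\cX_v^\zeta$ by the polynomial $(X-\zeta_v)(X-\zeta_v^{-1})$.

\begin{lemma}\label{local}
\begin{enumerate}[(1)]
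\item The unramified twists of extensions of $\epsilon^{-1}$ by $1$ form an irreducible component $\cX_v^{\rm m}$ of $\cX_v$, of dimension $5+f_v$. For $v\nmid p$ so do the unramified lifts. A $\Qp$-point of $\cX_v$ with pure Weil--Deligne representation is regular.
\item Let $p$ be odd and $v\nmid p$. The components of $\cX_v$ have dimension $5$ and characteristic zero, and each generic point of the special fibre lies on only one of them. The locus $\cX_v^\zeta$ is irreducible, of dimension $5$ and characteristic zero, and its special fibre has the same points as that of $\cX_v$.
\item Let $p$ be odd and $v\mid p$, with residue field different from $\bF_p$. Let $r_0,r_1$ be semistable lifts of the same type, where $r_0$ has weight two and $r_1$ has weights $h$ and is ordinary or of weight two. Then $\cX_v^h$ is equidimensional of dimension $5+f_v$. There are components $Z_v\ni r_0$ of $\cX_v$ and $Z_v'\ni r_1$ of $\cX^h_v$, and a generic point $\xi_v$ of the special fibre of $Z_v$, such that $\xi_v$ lies on no other component of $\cX_v$ or of $\cX_v^h$.
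\end{enumerate}
\end{lemma}

\begin{proof}
(1) The module $Z^1(G_v,\Oo(1))$ is free of rank $2+f_v$ and commutes with base change \cite[Lemma 3.7]{KW}. Hence the scheme of such extensions together with their stable line is a closed subscheme of $\bP^1_{R_v}$, formally smooth over $\Oo$ of relative dimension $4+f_v$. Its closed fibre $\bP^1_\bF$ is connected. So its image $\cX_v^{\rm m}$ is irreducible of dimension $5+f_v$, with irreducible special fibre. It contains all $\Qp$-points of $\cX_v$ with non-zero monodromy. For regularity see \cite[\S1.2]{Al}.

(2) This is \cite[Proposition 3.1]{Ta}; see also \cite[\S6.2]{ACC}.

(3) The crystalline locus has one component for each of the types (o) and (n), by \cite[Corollary 2.5.16]{Ki09} and \cite[Proposition 2.3]{Gee}. Its special fibre is generically reduced \cite{CEGS}, so these two components share no generic point of it; see \cite[\S5.3]{CN}. The special fibre of $\cX^{\rm m}_v$ contains tr\`es ramifi\'e extensions over $\bF[[t]]$, which are not finite flat. Being irreducible, it shares no generic point with the crystalline special fibre. This proves the claim in weight two. If $h_{\tau,2}-h_{\tau,1}=1$ for all $\tau$, twist by the subcharacter of $r_1$, which does not change special fibres. In the remaining case ordinary semistable lifts are crystalline, and $\cX_v^h$ is irreducible of dimension $5+f_v$ by \cite[\S\S3.3--3.4]{Ger}.
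\end{proof}

\subsection{Selmer groups}
For the rest of this section $F$ is a CM field of degree $2f$ containing $\zeta_{2p}$, and $\rb$ is semi-simple and satisfies Assumption \ref{ass}. Put $p^a=\#\mu_{p^\infty}(F)$. Let $\Sigma$ be a finite set of places containing those above $p$ and those where $\rb$ ramifies. We fix a non-principal ultrafilter on the positive integers, to which limits over $N$ and the words ``almost all $N$'' refer.

A \emph{Taylor--Wiles datum} $Q$ of size $s$ is a sequence of ordered sets $Q_N$ of $s$ places $w\notin\Sigma$, unramified and of degree one over $\bQ$, such that $q_w\equiv1\pmod{p^{N+a}}$ and $\rb(\mathrm{Frob}_w)$ has distinct eigenvalues. Let $\Gamma_N$ be the Galois group over $F$ of the maximal pro-$p$ extension of $F(\rb)$ unramified outside $\Sigma\cup Q_N$. These groups need a bounded number of generators, so $\Gamma_N=\Phi/\Phi_N$ for a fixed finitely generated free profinite group $\Phi$. For $V\subset\Phi$ open and normal, $V\Phi_N$ is the same for almost all $N$. We put
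$$\Gamma=\Gamma_Q=\varprojlim_V\Phi/V\Phi_N.$$
A continuous homomorphism from $\Gamma$ to a finite group amounts to one from $\Gamma_N$ for almost all $N$. There are maps $G_v\to\Gamma$, and $\Gamma_{Q'}$ surjects onto $\Gamma_Q$ if $Q'\supset Q$. Put
$$\Gamma'=\ker\epsilon,\qquad\Gamma''=\Gamma'\cap\ker\rb,\qquad\Omega=\{\phi\in\Gamma':\rb(\phi)\text{ has distinct eigenvalues}\}.$$
Since $\Gamma/\Gamma'\cong\bZ_p$, genericity shows that $\Omega\ne\emptyset$. By the Chebotarev theorem, for any $\phi\in\Omega$ we can enlarge $Q$ by a sequence of places whose Frobenius elements converge to $\phi$.

For a finite $\Oo[\Gamma]$-module $W$, let $H^i_Q(W)$ be the ultraproduct of the cohomology groups of the mapping fibres of
$$R\Gamma(G_{F,\Sigma\cup Q_N},W)\to\bigoplus_{v\in\Sigma}R\Gamma(G_v,W)\oplus\bigoplus_{w\in Q_N}H^2(G_w,W)[-2].$$
These groups are finite, and $H^0_Q=0$. For profinite $W$ we take inverse limits. Put $W^*=W^\vee(1)$. By Poitou--Tate duality $H^3_Q(W)$ is dual to $H^0(\Gamma,W^*)$, and $H^2_Q(W)$ is dual to the group $\Sel_Q(W^*)$ of classes in $H^1(\Gamma,W^*)$ which are trivial at $Q$. Enlarging $Q$ can only shrink this group.

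Let $r$ be a lift of $\rb$ and $M$ a finite module over its coefficient ring. Then $H^2(G_w,\ad r\otimes M)$ has length $2\len M$ for $w\in Q_N$ and almost all $N$. The Euler characteristic formulas give
\begin{equation}\label{euler}
\sum_i(-1)^i\len H^i_Q(\ad r\otimes M)=(4f-2s)\len M.
\end{equation}
Consider a square-zero extension of the coefficient ring with kernel $I$, and suppose that lifts of $r|_{G_v}$ are given for $v\in\Sigma$. The obstruction to lifting $r$ with these restrictions, up to conjugation by $1+M_2(I)$, lies in $H^2_Q(\ad r\otimes I)$. Indeed there is no local obstruction at $w\in Q_N$ for large $N$, because $r|_{G_w}$ is a sum of two characters. For profinite rings the same holds by compactness.

In the next two lemmas $B$ is a complete Noetherian local $\Oo$-algebra with residue field $\bF$.

\begin{lemma}\label{kill}
Let $r:\Gamma\to\GL_2(B)$ lift $\rb$, and suppose that the $B$-span of $r(\Gamma'')$ contains $\delta M_2(B)$. Let $M$ be a finitely generated $B$-module. After enlarging $Q$, the module $\delta^4\Sel_Q((\ad r\otimes M)^*)$ is a subquotient of $M^\vee/p^aM^\vee$.
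\end{lemma}

\begin{proof}
We have $(\ad r\otimes M)^*=M_2(M^\vee)(1)$, and its $H^1$ is an Artinian $B$-module. So we can enlarge $Q$, using finitely many elements of $\Omega$, in such a way that every class $\xi$ in the new Selmer group is trivial on the closed subgroup generated by any $\phi\in\Omega$. We argue on the old group $\Gamma$, from which $\xi$ is inflated.

On $\Gamma'$ put $d(\sigma)=\xi(\sigma)r(\sigma)$, so that $r+d$ is a representation over $B\oplus M^\vee$. It has the same characteristic polynomials as $r$ on $\Omega$. For $g\in\Omega$ and $h\in\Gamma''$ we have $gh^{\pm1}\in\Omega$, so the determinants also agree at $h$. The identity
$$\tr(g)\tr(h)=\tr(gh)+\det(h)\tr(gh^{-1})$$
then gives $\tr r(g)\cdot\tr d(h)=0$. The elements $\tr r(g)$ generate an ideal containing $\delta$. Hence $\delta\tr d=0$ on $\Gamma''$.

The rest is a quantitative form of Carayol's lemma. Extend $d$ to a derivation of $B[\Gamma'']$. If $r(x)=0$, then $\delta\tr(d(x)r(y))=0$ for all $y$, so $\delta^2d(x)=0$. Thus $\delta^2d$ induces a derivation $d'$ on the span of $r(\Gamma'')$. Put $Y=\sum_id'(\delta e_{i1})e_{1i}$. Applying $d'$ to $x\cdot\delta e_{i1}=\sum_jx_{ji}\delta e_{j1}$ gives $\delta d'(x)=Yx-xY$. So $\delta^3\xi$ is inflated from $\Gamma/\Gamma''$. Since $\delta M_2(M^\vee)^{\Gamma''}$ consists of scalars, $\delta^4\xi$ comes from $H^1(\Gamma/\Gamma'',M^\vee(1))$. By Assumption \ref{ass} this is $H^1(\Gamma/\Gamma',M^\vee(1))=M^\vee/p^aM^\vee$.
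\end{proof}

\begin{lemma}\label{newton}
Let $J\subset B$ be an ideal, $g\in\fm_B$ a non-zero-divisor on $J$, and $b\ge1$. Let $r:\Gamma\to\GL_2(B/g^{2b+2}J)$ lift $\rb$, and for $v\in\Sigma$ let $r_v$ be a lift of $r|_{G_v}$ to $B$. Suppose that $g^b$ kills $H^2_Q(\ad r\otimes J/g^{b+1}J)$. Then $r\bmod g^{b+2}J$ has a lift to $B$ whose restriction to each $G_v$ is conjugate to $r_v$ by an element of $1+M_2(g^{b+2}J)$.
\end{lemma}

\begin{proof}
Suppose that we have a solution $r_j$ modulo $g^jJ$, with $j\ge2b+2$. The square-zero ideals $I=g^jJ/g^{j+b+1}J$ and $I'=g^{j-b}J/g^{j+1}J$ are both isomorphic to $J/g^{b+1}J$, and the natural map $I\to I'$ becomes multiplication by $g^b$. This map carries the obstruction to lifting $r_j$ across $I$ to the obstruction to lifting $r_j\bmod g^{j-b}J$ across $I'$. So the latter vanishes. We obtain a solution $r_{j+1}\equiv r_j\pmod{g^{j-b}J}$, with conjugating matrices congruent in the same way. Now pass to the limit.
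\end{proof}

\subsection{Joining two lifts}
Let $\rho_0,\rho_1:G_F\to\GL_2(\Oo)$ be strongly irreducible lifts of $\rb$, unramified almost everywhere. Put
$$\Oo'=\Oo\times_\bF\Oo,\qquad A=\Oo'[[t]],\qquad r_0=(\rho_0,\rho_1):G_F\to\GL_2(\Oo').$$

\begin{prop}\label{join}
There are an integer $c$ and a finite Galois extension $L/F$ with the following property. Let $F'/F$ be a CM extension, linearly disjoint from $L$, over which Assumption \ref{ass} holds. Let $\Sigma$ be a finite set of places of $F'$ containing those above $p$. Suppose that $r_0|_{G_{F'}}$ and $LF'/F'$ are unramified outside $\Sigma$ and that $LF'/F'$ is split at $\Sigma$. Then over $F'$ there are a Taylor--Wiles datum $Q$ and a representation $r:\Gamma_Q\to\GL_2(A)$ such that:
\begin{enumerate}[(1)]
\item $r\bmod t=r_0$;
\item $r|_{G_v}=\beta_v\,r_0|_{G_v}\,\beta_v^{-1}$ for $v\in\Sigma$, with $\beta_v\in1+tM_2(A)$;
\item the $A$-span of $r(\Gamma'')$ contains $\fm_A^cM_2(A)$.
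\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal G=(1+tM_2(A))\rtimes r_0(\ker\rb)$. The $A$-span of its commutator subgroup contains $t^2e_{12}$ and $t^2e_{21}$, hence $t^4M_2(A)$. By strong irreducibility it also contains $p^jM_2(A)$ for some $j$. So it contains $\fm_A^cM_2(A)$ for some $c$. Put $b=4c+a$ and $m=2b+2$.

Every split embedding problem with finite nilpotent kernel over a number field has a proper solution \cite[Theorem 9.6.6]{NSW}. Hence $r_0\bmod p^m$ lifts to a surjection
$$r_1:G_F\to\bigl(1+tM_2(A/(p^m,t^m))\bigr)\rtimes\bigl(r_0(G_F)\bmod p^m\bigr).$$
Let $L$ be generated by $\zeta_{p^{a+1}}$ and the field cut out by $r_1$. Passing to $F'$ changes neither $a$ nor the image of $r_1$. The group $\Gamma''$ contains the commutators of $\ker\rb$. So, by Nakayama's lemma, (3) holds for every representation over a quotient of $A$ which lifts $r_1\bmod\fm_A^{c+1}$.

Glue $r_1$ and $r_0$ to a representation over $A/(p^mt,t^m)$. On $G_v$, for $v\in\Sigma$, it equals $r_0$, since $r_1$ is trivial there. Apply Lemma \ref{newton} with $B=A/t^m$, $J=tB$, $g=p$ and $r_v=r_0|_{G_v}$. Its hypothesis holds for a suitable $Q$ by Lemma \ref{kill} with $\delta=p^c$. We get a representation over $A/t^m$ satisfying (1)--(3).

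Now apply Lemma \ref{newton} with $B=J=A$ and $g=t$, taking for $r_v$ a conjugate of $r_0|_{G_v}$. The module $M=A/t^{b+1}$ has no $p$-torsion, so $M^\vee/p^aM^\vee=0$. Thus the hypothesis holds after enlarging $Q$, by Lemma \ref{kill} with $\delta=t^c$.
\end{proof}

\subsection{Pseudo-deformations}\label{sec:ps}
Let $\Pi$ be a finitely generated profinite group with a representation in $\GL_2(\bF)$. We write $R_\Pi^{\rm ps}$ for the deformation ring of its determinant in the sense of \cite{Ch}. The framed deformation ring is a completed local ring of a scheme of representations. That scheme is of finite type over $R^{\rm ps}_\Pi$ and is a $\mathrm{PGL}_2$-torsor over the open locus of absolutely irreducible points (\cite[Corollary 2.23]{Ch}, \cite[\S3]{WE}). So the framed ring is flat over this locus, with fibres of dimension $3$ over its points of dimension one.

We put $R^{\rm ps}=R^{\rm ps}_\Gamma$. Let $R^\square$ classify lifts of $\rb$ to $\Gamma$ together with a framing at each $v\in\Sigma$, up to strict equivalence. It is a power series ring in $4\#\Sigma-4$ variables over the framed ring. If $\rb$ is trivial at the places of $\Sigma$, it is an algebra over $R^{\rm loc}=\widehat\bigotimes_{v\in\Sigma}R_v$, and $H^1_Q$ computes its relative tangent spaces.

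\section{Hecke algebras}\label{sec:hecke}

In this section $F$ is a CM field of degree $2f$, the representation $\rb$ is generic and trivial at the places above $p$, and we make the following assumption.

\begin{assumption}\label{field}
We have $\zeta_{2p}\in F$ and $f_v\le f/2$ for all $v\mid p$. Each rational prime which ramifies in $F$ or lies below $\Sigma$ splits in an imaginary quadratic subfield of $F$.
\end{assumption}

Put $d=4f$. Let $X_K$ be the locally symmetric space of $\GL_2/F$ of level $K$, as in \cite{ACC}. It has dimension $d-1$. If $K$ is not neat we use orbifold cohomology. We write $\bT^S$ for the spherical Hecke algebra over $\Oo$ away from $S$.

\subsection{Results from the literature}
\begin{thm}[{\cite{Sch}, \cite[Theorem 1.6]{He}}]\label{hevesi}
Let $K$ be neat and $W$ a finite $\Oo[K]$-module. Let $S$ consist of the places above a finite set of rational primes containing $p$. Suppose that each $v\notin S$ at which $K$ or $W$ ramifies has residue characteristic split in an imaginary quadratic subfield of $F$. Consider the algebra generated by the Bernstein centres at all $v\notin S$ acting on $H^*(X_K,W)$. Modulo an ideal whose nilpotence degree is bounded in terms of $f$, it carries a continuous two-dimensional determinant of $G_F$ compatible with the semi-simple local Langlands correspondence at all $v\notin S$.
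\end{thm}

This is stated for constant coefficients. The Hochschild--Serre spectral sequence gives the version above. It also gives one for non-neat $K$, with a bound depending on the cohomological degree. Comparing two choices of auxiliary neat level shows that no extra ramification is introduced.

Fix $v\mid p$. Consider $\GL_n(F_v)$ at Iwahori level, with the algebraic coefficient lattice corresponding to Hodge--Tate weights $h_{\tau,1}<\dots<h_{\tau,n}$. Let $z_j$ be the central Hecke operator with eigenvalue
\begin{equation}\label{zj}
e_j(\alpha_1,\dots,\alpha_n)\prod_\tau\tau(\varpi_v)^{-(h_{\tau,1}+\dots+h_{\tau,j})},
\end{equation}
where the $\alpha_i$ are the Frobenius eigenvalues of the Tate-normalized parameter and $e_j$ is the elementary symmetric function. Up to a unit, $z_j$ is the usual rescaling of the integer-valued Bernstein function of the $j$th minuscule coweight, so it acts on integral cohomology. For $n=2$ the rescaled operator $U_v$ satisfies $U_v^2\equiv z_1U_v\pmod\varpi$. So $z_1$ is invertible on $U_v$-ordinary parts.

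Let $\tilde G=U(2,2)$ over the maximal totally real subfield $F^+$, with Siegel parabolic $P=\GL_2\ltimes\cN$. Let $\bar v$ be the place of $F^+$ below $v$, so that $\tilde G(F^+_{\bar v})=\GL_4(F_v)$. Let $\tilde X$ be a locally symmetric space for $\tilde G$ of neat level, Iwahori at $\bar v$. It has dimension $2d$. Let $\tilde V$ be an algebraic coefficient lattice. We use three facts.

\begin{enumerate}[(U1)]
\item Let $\tilde\fm$ be a maximal ideal of the spherical Hecke algebra. Suppose that $\ell\equiv1\pmod p$ splits completely in $F$, is prime to the level, and that $\tilde\fm$ has four distinct Satake eigenvalues at each place above $\ell$. Then $H^d(\tilde X,\tilde V)_{\tilde\fm}$ is torsion-free and surjects onto $H^d(\partial\tilde X,\tilde V)_{\tilde\fm}$. This follows from Koshikawa's form \cite[Theorem 1.3]{Ko} of the theorem of Caraiani and Scholze; see \cite[\S2.1]{CN}.
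\item Each system of eigenvalues of the spherical operators and the $z_j$ in $H^*(\tilde X,\tilde V)[1/p]$ has an associated representation $G_F\to\GL_4(\Qp)$. At $v$ it is semistable, with the weights $h_{\tau,i}$ and the Frobenius eigenvalues given by \eqref{zj}. Indeed, by \cite{FS} the system is induced from a regular algebraic cuspidal representation of a Levi subgroup. For unitary factors we apply \cite[Theorem 2.3.3]{ACC}. For general linear factors we apply the main theorem of \cite{AHTW}: $r_\iota(\pi)$ is de Rham with the expected weights and satisfies semi-simplified local-global compatibility at $p$.
\item The nilradical of the spherical Hecke algebra acting on $H^*(\tilde X,\tilde V)[1/p]$ has nilpotence degree bounded in terms of $f$. Indeed, interior cohomology is semi-simple, and the Borel--Serre stratification gives a filtration of bounded length by subquotients of modules induced from the interior cohomology of Levi subgroups.
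\end{enumerate}

\subsection{Points}
Let $S_N\supset\Sigma$ be finite sets, such that only finitely many places lie in $S_N$ for almost all $N$. Let $\Lambda$ be a local $\Oo$-algebra which is a complete discrete valuation ring with finite residue field. A \emph{point} $x$ consists of homomorphisms $x_N:\bT^{S_N}\to\Lambda/\fm_\Lambda^{n_N}$, with $n_N\to\infty$, and lifts $\rho_N:G_{F,S_N}\to\GL_2(\Lambda/\fm_\Lambda^{n_N})$ of $\rb$ whose Frobenius polynomials are the Hecke polynomials of $x_N$. In the limit we get
$$x:\prod_N\bT^{S_N}\to\Lambda,\qquad\rho_x:\prod_NG_F\to\GL_2(\Lambda).$$
The restriction of $\rho_x$ to the diagonal $G_v$ is continuous. We call $x$ \emph{irreducible} if $\rho_x$ is absolutely irreducible over $\operatorname{Frac}\Lambda$.

We say that $x$ \emph{occurs} in a sequence of $\bT^{S_N}$-modules $M_N$ if it kills $\prod_N\operatorname{Ann}M_N$. Since $\Lambda$ is a domain, the sequences in which $x$ does not occur form a Serre subcategory. We often omit $N$. By the Artin--Rees lemma, occurrence in cohomology with finitely generated coefficients $W_N$ implies occurrence with coefficients $W_N/p^{m_N}$ for suitable $m_N$.

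\begin{lemma}\label{boundary}
Let $x$ be irreducible, and let $K_N$ and $W_N$ be levels and coefficients unramified outside $S_N$.
\begin{enumerate}[(1)]
\item The point $x$ does not occur in $H^i(\partial X_{K_N},W_N)$.
\item If $p$ is odd and $K_N$ does not contain the scalar $\zeta_p\in F^\times$, then $x$ does not occur in $H^i(X_{K_N},W_N)$ for $i>d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Hochschild--Serre we may take the level neat and the coefficients finite and constant. The boundary cohomology has a filtration of bounded length, on whose graded pieces the Hecke algebra acts through that of the diagonal torus \cite[\S\S3--4]{NT}. By class field theory the Hecke polynomials there are those of a sum of two characters. So occurrence would give $\tr\rho_x(g_1g_2g_3)=\tr\rho_x(g_2g_1g_3)$ for all $g_i$, contrary to irreducibility.

(2) Compare \cite[\S5]{AKT}. We may take $W$ finite. Let $\Delta\subset\GL_2(F)$ be the arithmetic group of a component of $X_K$, and let $\mathcal A$ be the set of unordered pairs of distinct points of $\bP^1(F)$. A non-trivial finite $p$-subgroup of $\Delta$ is diagonalizable over $F$, as $p$ is odd and $\zeta_p\in F$. It contains no scalar other than $1$. So it fixes one element of $\mathcal A$ and acts freely on the rest.

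It follows that the cokernel of $W\to\operatorname{Maps}(\mathcal A,W)$ has no higher cohomology on finite subgroups of $\Delta$. Its $\Delta$-cohomology therefore vanishes in degrees $\ge d$, and this map is injective on $H^i(\Delta,-)$ for $i>d$. By averaging over each pair, the map factors through $\operatorname{Maps}(\bP^1(F),W)$, whose cohomology is that of the boundary. Now apply (1).
\end{proof}

\subsection{Local-global compatibility at $p$}
Let $V$ be an algebraic coefficient lattice at $v$ and $v^c$, corresponding to weights $h$ at $v$. In weight two at $v$ put $H^i_\circ=H^i$. Otherwise let $H^i_\circ\subset H^i$ be the summand on which $z_1$ is invertible.

\begin{prop}\label{lgc}
Let $K_N$ be Iwahori at $v$ and $v^c$, and let $W_N$ be coefficients on which $K_N$ acts through its components at $S_N\setminus\{v,v^c\}$. Let $x$ be an irreducible point occurring in $H^i_\circ(X_{K_N},V\otimes W_N)$. Suppose that $V=\Oo$ or that $\Lambda$ has characteristic zero. Then $\rho_x|_{G_v}$ is a point of $\cX_v^h$.
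\end{prop}

\begin{proof}
\emph{Step 1: twisting.} We may enlarge $S_N$ and pass to neat levels. If $\Lambda$ has characteristic zero, modules killed by a fixed power of $p$ are negligible, so the choice of the lattice $V$ does not matter. Put $r^\perp=r^{c,\vee}\otimes\epsilon^{-3}$. After twisting by a power of $\epsilon$, we have $V=\tilde V^{\cN}$ for an algebraic lattice $\tilde V$ for $\tilde G$ at $\bar v$. The weights $h$ are then the two smallest weights of $\tilde V$.

Choose $\ell$ as in the definition of genericity, prime to almost all $S_N$. By the Grunwald--Wang theorem there is a character $\theta$ of finite order prime to $p$, unramified above $p\ell$, with the following properties: $u=\theta(\mathrm{Frob}_v)$ satisfies $u^2\ne1$; $\theta(\mathrm{Frob}_{v^c})=1$; and $\rb\theta\oplus(\rb\theta)^\perp$ has four distinct Frobenius eigenvalues at each place above $\ell$. We shrink the level at the ramified places of $\theta$ and twist by $\theta$. From now on $x$, $\rb$ and $\cX^h_v$ denote the twisted objects, and cohomology is localized at the maximal ideal of $\rb$.

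\emph{Step 2: the top degree.} Let $j$ be the largest degree in which $x$ occurs, for any sequence $(K_N,W_N)$ as in the statement with $K_N$ neat. Modulo our Serre subcategory, $H^j_\circ$ is right exact in $W$. Every finite $W$ is a quotient of a sum of modules induced from any sufficiently small subgroup. By Shapiro's lemma there are $m=m_N$ such that $x$ occurs in $H^j_\circ(X_K,V/p^m)$ for all $K$ which are small enough at $S_N\setminus\{v,v^c\}$. Take $K$ to be a principal congruence subgroup at those places.

Poincar\'e duality, composed with the automorphism $g\mapsto g/\det g$, respects the spherical operators and the summand $H_\circ$. By Lemma \ref{boundary}, $x$ therefore also occurs in degree $d-1-j$. Hence $j\ge d/2$.

Let $\cN'$ be the product of the integral points of $\cN$ at the $p$-adic places other than $\bar v$. It is a free $\bZ_p$-module of rank $4(f-f_v)\ge d/2\ge d-j$. We may assume that $K$ acts trivially on $\cN'/p^m$. Put
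$$D=R\Gamma_\circ(X_K,V\otimes R\Gamma(\cN',\Oo)),$$
and define $D_c$ in the same way with compact supports. The Leray spectral sequence $E$ of $D$ maps to the spectral sequence $\ov E$ of $D/p^m$. The latter degenerates by the Leray--Hirsch theorem, because the homomorphisms $\cN'\to\Oo/p^m$ extend to $K\ltimes\cN'$. The point $x$ occurs in $\ov E_2^{j,d-j}$.

Modulo our Serre subcategory, $E_2^{j,d-j}$ surjects onto $\ov E_2^{j,d-j}$ and supports no differentials, by the maximality of $j$. The differentials into it map to zero in $\ov E$. So $x$ occurs in $E_\infty^{j,d-j}$, hence in $H^d(D)$. By Lemma \ref{boundary} it occurs in the image of $H^d(D_c)\to H^d(D)$.

\emph{Step 3: the unitary group.} Choose a neat level $\tilde K$, Iwahori at $\bar v$, whose intersection with $P$ is a semi-direct product with Levi part $K$ and with the integral points of $\cN$ as unipotent part at $p$. Let $Y\subset\partial\tilde X$ be the Siegel stratum, which is open. Its cohomology, with or without supports, is obtained from the completed cohomology of $\GL_2$ by inducing from $P$ and taking derived $\tilde K$-invariants (\cite[\S3]{NT}, \cite[\S4.1]{CN}). Keep the functions supported on the identity double coset, and at $\bar v$ take underived $\cN$-invariants. This gives compatible maps
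$$D_c\to R\Gamma_c(Y,\tilde V),\qquad D\to R\Gamma(Y,\tilde V).$$
They are split injective, since $\tilde K\cap P$ is a semi-direct product and $V$ is a direct summand of $\tilde V$ over the Levi subgroup. They are equivariant, through the Satake transform, for the spherical operators and for the $z_i$, since the Bernstein centre is compatible with parabolic induction. The map $H^d_c(Y)\to H^d(Y)$ factors through $H^d(\partial\tilde X)$. So the image found in Step 2 is a subquotient of $H^d(\partial\tilde X,\tilde V)$.

On parameters the Satake transform is $r\mapsto r\oplus r^\perp$. As $h_{\tau,2}<h_{\tau,3}$, formula \eqref{zj} shows that $z_1,z_2$ for $\GL_4$ map to $z_1,z_2$ for $\GL_2(F_v)$, modulo $\varpi$. The operator $z_2$ for $\GL_2(F_v)$ is the rescaled action of a central element, with residual eigenvalue $u^2$ by class field theory.

Let $\tilde x$ be the pullback of $x$, and $\tilde\fm$ its maximal ideal. By (U1), $\tilde x$ occurs in the summand of $H^d(\tilde X,\tilde V)_{\tilde\fm}$ on which $z_2-u^2$ is topologically nilpotent and, outside the weight two case, $z_1$ is invertible. Let $\tilde\bT_N$ be the reduced spherical Hecke algebra of this summand. It is finite and flat over $\Oo$. By (U3), after decreasing $n_N$, the map $\tilde x_N$ factors through $\tilde\bT_N$. By (U2) and the Chebotarev theorem, $\tilde\bT_N$ carries a four-dimensional determinant $\tilde D_N$, which $\tilde x_N$ takes to that of $\rho_N\oplus\rho_N^\perp$.

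Let $\tilde r$ be the representation at a $\Qp$-point of $\tilde\bT_N$. Since $z_2$ is a unit, the Newton and Hodge polygons of $\tilde r|_{G_v}$ meet at $2$. So $\tilde r|_{G_v}$ has a semistable subrepresentation $r'$ of weights $h$, which is ordinary if $z_1$ is a unit. Its residual determinant takes Frobenius to $u^2$. The residual constituents of $\tilde r|_{G_v}$ are $\theta,\theta,1,1$, so those of $r'$ are $\theta,\theta$. Thus $r'$ is isomorphic to a point of $\cX_v^h$.

\emph{Step 4: extracting $\rho_x$.} Let $\phi\in G_v$ be the prime-to-$p$ part of a Frobenius lift, and put $e=(\phi-1)/(u-1)\in\Oo[G_v]$. It projects $\tilde r$ onto $r'$, and $\rho_x\oplus\rho_x^\perp$ onto $\rho_x$. Choose $g_1,\dots,g_4\in\prod_NG_F$ such that the $\rho_x(g_i)$ are linearly independent. Let $\Pi$ be the profinite free product of $G_v$ and the free group on $y_1,\dots,y_4$. Let it act on $r'$ and on $\rho_x$, with $y_i$ acting as $eg_ie$.

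A product of such generators acts through an element $\gamma\in e\,\Oo[G_F]\,e$. Its trace on $r'$ is the trace of $\gamma$ on $\tilde r$, and its determinant on $r'$ is $\tilde D_N(\gamma+1-e)$. Both lie in $\tilde\bT_N$, and applying $\tilde x_N$ shows that the determinant is a unit. We get maps $R_\Pi^{\rm ps}\to\tilde\bT_N$ whose composites with $\tilde x_N$ converge to the irreducible point $\rho_x|_\Pi$.

Let $\mathfrak J\subset\Oo[[G_v]]$ be the common annihilator of the $\Qp$-points which define $\cX^h_v$. Consider the conditions that the trace vanish on $\mathfrak J\cdot\Pi$ and that the determinant on inertia be that of these points. They hold over the flat rings $\tilde\bT_N$. So $\rho_x|_\Pi$ is a specialization of a point of $\Spec R^{\rm ps}_\Pi[1/p]$ satisfying them. By the flatness in \S\ref{sec:ps}, the same is true in the framed ring of $\Pi$. There $\rho_x|_\Pi$ is thus in the closure of irreducible $\Qp$-points satisfying the conditions. These points are killed by $\mathfrak J$.

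It remains to show that such a point lies in $\cX_v^h$. Its finite quotients are $G_v$-subquotients of sums of lattices in points of $\cX^h_v$. By Liu's theorem \cite{Liu}, it is semistable, with weights in any interval containing the $h_{\tau,i}$. In weight two, the determinant then forces the weights to be $h$. In the ordinary case let $\psi_1,\psi_2$ be the inertial characters determined by $h$. The elements $(\sigma-\psi_1(\sigma))(\sigma'-\psi_2(\sigma'))$, for $\sigma,\sigma'$ in inertia, lie in $\mathfrak J$. Together with the determinant, they force the point to be ordinary with weights $h$.
\end{proof}

\section{A modularity lifting theorem}\label{sec:lift}

\begin{thm}\label{lift}
Let $F$ be a CM field and $p$ any prime. Let $\rho_0,\rho_1:G_F\to\GL_2(\Qp)$ be strongly irreducible and unramified almost everywhere, with $\rb_0\cong\rb_1$ satisfying Assumption \ref{ass}. Suppose that:
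\begin{enumerate}[(1)]
\item $\rho_0$ is modular, of weight two above $p$, and pure at every finite place;
\item at each $v\mid p$, $\rho_1$ is ordinary or of weight two, and has the same type as $\rho_0$;
\item if $p=2$, then $\rho_1$ has weight two and type \textup{(m)} at all $v\mid2$, and at each $v\nmid2$ either both or neither of $\rho_0,\rho_1$ is potentially unramified.
\end{enumerate}
Then $\rho_1$ is modular.
\end{thm}

\begin{proof}
\emph{Step 1: base change.} Adjoin $\zeta_{2p}$ to $F$. After enlarging $E$ we may assume that both $\rho_i$ lift the same semi-simple $\rb$. Write $\rho_0=r_\iota(\pi)$ and let $L$ be as in Proposition \ref{join}. Let $\Sigma=\Sigma_p\sqcup\Sigma_0$ consist of the places above $p$ and above the rational primes at which $\rho_0$, $\rho_1$, $\pi$ or $L/F$ ramifies. By a solvable extension, disjoint from the Galois closure of $L$, we arrange that:
\begin{itemize}
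\item for $v\in\Sigma$, the extension $L$ splits, $\rb|_{G_v}$ is trivial, both $\rho_i|_{G_v}$ are semistable, $\pi_v$ has Iwahori-fixed vectors, and the residue field is not $\bF_p$;
\item Assumption \ref{field} holds.
\end{itemize}
For the second point we adjoin a real quadratic field in which $p$ splits and then three imaginary quadratic fields, as in the proof of \cite[Theorem 6.1.1]{ACC}. We enlarge $E$ so that products of local components, and of components of their special fibres, are irreducible.

Take $Q$, $r$ and $\beta_v$ from Proposition \ref{join}. The two projections $\Oo'\to\Oo$ give maps $\Spec\Oo[[t]]\to\Spec R^\square$. Let $\mathcal P_0,\mathcal P_1$ be the closures of their images. The set $\mathcal P_i$ is irreducible and contains a point $x_i$ corresponding to $\rho_i$. Its image in $\Spec R^{\rm loc}$ lies in the closure of the image of $x_i$. Both $\mathcal P_i$ contain the point $\bar x:R^\square\to\bF[[t]]$ given by $r\bmod\fm_{\Oo'}$. This point is irreducible and lies over the closed point of $\Spec R^{\rm loc}$.

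Apply Lemma \ref{kill} at $x_0$ with $M=\Oo$, and at $\bar x$ with $M=\bF[[t]]$. After enlarging $Q$, the groups $H^2_Q$ and $H^3_Q$ have rank $0$ at $x_0$. At $\bar x$ the rank of $H^2_Q$ is at most $1$, and that of $H^3_Q$ is at least $1$, because of the scalars. By \eqref{euler}, at both points the tangent space relative to $R^{\rm loc}$ has dimension at most $g=2s-4f$. Put
$$e=4\#\Sigma+2f+g.$$

\emph{Step 2: patching.} Let $K$ be Iwahori at $\Sigma$ and maximal elsewhere, with one exception. If $p$ is odd, choose $v_0\notin\Sigma$ with $q_{v_0}\not\equiv1\pmod{p^{a+1}}$, and require the determinant modulo $v_0$ to have order prime to $p$. Then $\zeta_p\notin K$.

We use three coefficient systems. The first is $\Oo$. The second, for $p$ odd only, is the character $\operatorname{diag}(y,y')\mapsto\zeta_v(y/y')$ of the Iwahori subgroups at $\Sigma_0$. The third is the algebraic lattice $V_1$ corresponding to the weights $h$ of $\rho_1$.

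Let $K_0(Q_N)\subset K$ be Iwahori at $Q_N$, and let $K_1(Q_N)$ be the kernel of its map to $\Delta_N=(\bZ/p^N)^{2s}$ given by the diagonal entries. The scalars $\mu_{p^a}(F)$ map trivially to $\Delta_N$. They act trivially on our coefficients; for $V_1$ this holds because $\epsilon\det\rho_1$ is crystalline and unramified outside $p$. The condition at $v_0$ only removes a direct factor $\mu_{p^a}(F)$ from each arithmetic group. So our cohomology groups are quotients of those with maximal level at $v_0$, and $v_0$ introduces no ramification.

For each coefficient system, take the direct summand of $R\Gamma(X_{K_1(Q_N)},-)$ defined by the maximal ideal of $\rb$, by a choice of residual eigenvalue of $U_w$ for each $w\in Q_N$, and by $U_v$-ordinarity at those $v\mid p$ where $\rho_1$ is not of weight two. Represent its $\Oo$-dual by a minimal complex of finite free $\Oo[\Delta_N]$-modules in homological degrees $\ge0$.

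The $\Delta_N$-coinvariants give the corresponding complex at level $K$. This is the usual argument \cite[Lemma 6.5.9]{ACC}. It needs only Theorem \ref{hevesi} at $w$, and the fact that restriction followed by projection to one $U_w$-eigenspace is an isomorphism when $q_w\equiv1\pmod p$ and the two residual eigenvalues are distinct. That fact holds for every $p$. So the ranks are independent of $N$.

Taking ultraproducts modulo open ideals, and then inverse limits, we get complexes $C,C',C''$ of finite free modules over $S_\infty=\Oo[[\bZ_p^{2s}]]$, with an action of $\prod_N\bT^{S_N}$ up to homotopy. Here $S_N$ consists of $\Sigma\cup Q_N$ and a fixed finite set of auxiliary places. The three complexes have the same reduction $\ov C$ modulo $\varpi$. For $C''$ this is the independence of ordinary parts on the weight \cite[\S5.2]{ACC}; the weight character is trivial modulo $\varpi$ because $\rb|_{G_v}$ is trivial. If $p=2$ then $C''=C$.

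Let $\bT$ be the $S_\infty$-algebra generated by the Hecke operators on the homology of $C,C',C'',\ov C$ in degrees $\le d+1$. The nilpotence bound in Theorem \ref{hevesi} is uniform, so in the limit we get a map $R^{\rm ps}\to\bT^{\rm red}$. It is finite, since the diamond operators are roots of the characteristic polynomials of inertia at $Q$. For a finite $\bT$-module $M$, let $\operatorname{gr}M$ be its associated graded module for the nilradical, and put $M^\square=\operatorname{gr}M\otimes_{R^{\rm ps}}R^\square$. By flatness, the length of $M^\square$ at a prime of the irreducible locus is additive in $M$.

An irreducible prime of dimension one in the support of one of the modules $H_i(-)^\square$ defines a point in the sense of Section \ref{sec:hecke}. This point occurs in the corresponding $H^i$ at level $K_0(Q_N)$, with the coefficients tensored by duals of finite quotients of $S_\infty$. Such primes are dense in every closed subset of the irreducible locus. By Theorem \ref{hevesi} and Proposition \ref{lgc}, on the irreducible locus:
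\begin{equation}\label{supp}
\begin{array}{ll}
H_i(C)^\square&\text{is supported over }\prod_{\Sigma}\cX_v,\\[2pt]
H_i(C')^\square&\text{is supported over }\prod_{\Sigma_p}\cX_v\times\prod_{\Sigma_0}\cX_v^\zeta,\\[2pt]
H_i(C'')^\square[1/p]&\text{is supported over }\prod_{\Sigma_p}\cX^h_v\times\prod_{\Sigma_0}\cX_v.
\end{array}
\end{equation}
For $p$ odd, Lemma \ref{boundary} shows that degrees $i>d$ contribute nothing there.

\emph{Step 3: the point $x_0$.} Let $\cX\subset\Spec R^\square$ be the preimage of $\prod_\Sigma\cX_v$. By Lemma \ref{local}(1) and Step 1, its local ring at $x_0$ has embedding dimension at most $e$. By \S\ref{sec:ps}, the support of $\operatorname{gr}H_*(C)$, localized at $\rho_0$, has dimension at most
$$e-(4\#\Sigma-1)=2s-(2f-1).$$
The primes of $\bT$ above $\rho_0$ lie over the augmentation ideal $\mathfrak a$ of $S_\infty$. They cut out a direct summand of $C\otimes\widehat S_{\infty,\mathfrak a}$. Its reduction modulo $\mathfrak a$ computes the $\rho_0$-part of the rational homology of $X_K$, with the ordinarity conditions imposed. This is non-zero, because $\pi$ contributes to it; by \cite{AHTW}, $\pi_v$ has an ordinary vector wherever $\rho_0$ has type (o) or (m). It is cuspidal, since $\rho_0$ is irreducible, and so it lies in degrees $[f,3f-1]$ (see the proof of \cite[Theorem 2.4.10]{ACC}).

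The ring $\widehat S_{\infty,\mathfrak a}$ is regular of dimension $2s$. By \cite[Lemma 6.2]{CG}, our summand has homology in only one degree, and the dimension bound is attained. So $\cX$ is regular of dimension $e$ at $x_0$. Its unique component $\mathcal W$ through $x_0$ has dimension $e+1$ and lies in the support of exactly one $H_i(C)^\square$. Since $x_0\in\mathcal P_0\subset\cX$, we have $\mathcal P_0\subset\mathcal W$. Hence $\bar x\in\mathcal W$.

\emph{Step 4: the point $\bar x$.} Let $\widehat R$ be the completed local ring of $R^\square[[t]]$ at the kernel of its map to $\bF[[t]]$, and put $\widehat M=M^\square\otimes\widehat R$. Let $B$ be a power series ring in $g$ variables over the completed local ring of $R^{\rm loc}[[t]]$ at $\fm_{R^{\rm loc}}[[t]]$. Both rings have residue field $\bF((t))$, and Step 1 gives a surjection $B\to\widehat R$.

If $Z\subset\Spec R^{\rm loc}$ is closed and irreducible, its preimage $Z_B\subset\Spec B$ is irreducible of dimension $\dim Z+g$. Indeed, the normalization of $\Oo(Z)$ is local. So the localization of $\Oo(Z)[[t]]$ in question is excellent and unibranch, and its completion is a domain.

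Let $Z_p\times Y_0$ be the component of $\prod_{\Sigma_p}\cX_v\times\prod_{\Sigma_0}\cX_v$ through $\rho_0$. Then $(Z_p\times Y_0)_B$ is irreducible of dimension $e+1$. It contains the preimage of $\mathcal W$ in $\Spec\widehat R$, which has the same dimension, so the two are equal. We claim that
\begin{equation}\label{goal}
Z_B\subset\operatorname{Supp}\widehat{H_*(C'')}\quad\text{for some component $Z$ of }\textstyle\prod_{\Sigma_p}\cX^h_v\times\prod_{\Sigma_0}\cX_v\text{ through }\rho_1.
\end{equation}
For $p=2$ we can take $Z=Z_p\times Y_0$, by hypothesis (3) and Lemma \ref{local}(1).

Let $p$ be odd, and take $Z_v,Z_v',\xi_v$ from Lemma \ref{local}(3), so that $Z_p=\prod Z_v$. Let $Y$ be a component of $\prod_{\Sigma_0}\cX_v$ and $\ov Y$ a component of its special fibre. Let $\xi$ be the generic point of $(\prod\ov{\{\xi_v\}}\times\ov Y)_B$. By \eqref{supp} and Lemma \ref{local}, the only possible proper generization of $\xi$ in the support of $\widehat{H_*(C)}$ is the generic point $\eta_Y$ of $(Z_p\times Y)_B$. For $C'$ it is the generic point $\eta'$ of $(Z_p\times\prod\cX_v^\zeta)_B$, which does not depend on $Y$. The exact sequences
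$$0\to H_i(C)/\varpi\to H_i(\ov C)\to H_{i-1}(C)[\varpi]\to0,$$
and those for $C'$, give
\begin{align*}
\mu(\xi):=\sum_i(-1)^i\len\widehat{H_i(\ov C)}_\xi
&=m\sum_i(-1)^i\len\widehat{H_i(C)}_{\eta_Y}\\
&=m'\sum_i(-1)^i\len\widehat{H_i(C')}_{\eta'}.
\end{align*}
Here $m,m'>0$ are the lengths of $B_\xi/(\eta_Y,\varpi)$ and $B_\xi/(\eta',\varpi)$. For $Y=Y_0$ the first line is non-zero by Step 3. The second line then shows that $\mu(\xi)\ne0$ for every $Y$.

Take $Y$ through $\rho_1$. If all the modules $\widehat{H_i(C'')}_\xi$ were killed by a power of $\varpi$, they would have finite length, and the sequences for $C''$ would give $\mu(\xi)=0$. So their support contains a generization $\eta$ of $\xi$ of characteristic zero, and $\dim B/\eta\ge e+1$. By \eqref{supp}, $\eta$ is the generic point of $Z_B$ for a component $Z$ of $\prod_{\Sigma_p}\cX^h_v\times\prod_{\Sigma_0}\cX_v$. Since $\xi\in Z_B$, Lemma \ref{local} gives $Z=\prod Z'_v\times Y$. This proves \eqref{goal}.

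\emph{Step 5: the point $x_1$.} As $\bar x\in\mathcal P_1$, flatness shows that the generic point of $\mathcal P_1$ lifts to $\Spec\widehat R$. The lift lies in $Z_B$. So $\mathcal P_1$, and with it $x_1$, lies in the support of $H_*(C'')^\square$. The summand of $C''\otimes\widehat S_{\infty,\mathfrak a}$ belonging to $\rho_1$ is thus non-zero. By Nakayama's lemma so is its reduction modulo $\mathfrak a$. Hence the eigenvalues of $\rho_1$ occur in $H^*(X_K,V_1)[1/p]$. Since $\rho_1$ is irreducible, they come from a regular algebraic cuspidal representation \cite{FS}.
\end{proof}

\section{Hypergeometric varieties and Eisenstein congruences}

Let $F$ be a CM field containing $\mu_m$, let $\alpha,\beta:\mu_m\to\mathbf C^\times$ be non-trivial characters, and let $t\in F\setminus\{0,1\}$. Write $\mathcal L_\alpha$ for the Kummer sheaf of $\alpha$, and $\alpha[t]$ for the character of $G_F$ on its stalk at $t$. For a prime $\ell$ put
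$$V_\ell(\alpha,\beta,t)=H^1_c\Bigl(\bP^1_{\ov F}\setminus\{0,1,t,\infty\},\ \mathcal L_\alpha(x)\otimes\mathcal L_\beta\bigl(\tfrac{x-t}{x-1}\bigr)\Bigr).$$
This is a two-dimensional eigenspace in the $H^1$ of an abelian variety $J$, the primitive part of the Jacobian of the cyclic cover defined by the sheaf. The field $\bQ(\alpha,\beta)$ acts on $J$ and has degree $\dim J$. So the $V_\ell$ form a compatible system $V(\alpha,\beta,t)$, pure at every place, whose modularity does not depend on $\ell$. The local monodromies are $\alpha^{\pm1},\beta^{\pm1}$, so the Chevalley--Weil formula shows that each $V_\ell$ has weight two.

At any place, $J$ has either potentially good or potentially totally toric reduction. In the second case we call $V$ \emph{multiplicative} there. If this happens at some place, every $V_\ell$ is strongly irreducible: it is semi-simple on open subgroups by Faltings' theorem, and has non-zero monodromy. Below, bars denote reduction modulo $\ell$.

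\subsection{Residual representations}
\begin{lemma}\label{residual}
\begin{enumerate}[(1)]
\item The representation $\ov V_\ell(\alpha,\beta,t)$ depends only on $\bar\alpha,\bar\beta,t$. It is $1\oplus\bar\alpha[t]$ if $\bar\beta=1\ne\bar\alpha$, and $1\oplus\bar\beta[t]$ if $\bar\alpha=1\ne\bar\beta$.
\item Let $\bar\alpha,\bar\beta\ne1$. If $\ell\le3$, suppose that $\bar\alpha\bar\beta$ and $\bar\alpha/\bar\beta$ have order at least $7$. Fix $t_*\in F^\times$ and $k\ge1$. Then $\ov V_\ell(\alpha,\beta,t_*u^k)$ satisfies Assumption \ref{ass} for $u$ outside a thin subset of $(\operatorname{Res}_{F/\bQ}\mathbf A^1)(\bQ)$. If moreover $\bar\alpha\bar\beta\ne1$ or $\bar\alpha^2=1$, the same is true of $\ov V_\ell(\alpha,\beta,t)$ for $t$ outside a thin subset of $\bQ$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In the Grothendieck group, $-\ov V_\ell$ is the Euler characteristic of the reduced sheaf. If $\bar\beta=1\ne\bar\alpha$, that sheaf extends to $\mathbf G_m$, where it has no cohomology. So $\ov V_\ell$ is the sum of its stalks at $1$ and $t$. In the other case we get the stalks at $0$ and $\infty$.

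(2) As $t$ varies, $V$ is a hypergeometric local system \cite{BH,GPR}. Its local monodromy $\gamma_1$ is unipotent, $\gamma_0$ has eigenvalues $\{1,\alpha\beta\}$, and $\gamma_\infty^{-1}$ has eigenvalues $\{\alpha,\beta\}$. These two sets are disjoint modulo $\ell$. Hence the reduction is absolutely irreducible, and $\gamma_1$ has order $\ell$ in it.

By Dickson's classification, the projective image is $\mathrm{PSL}_2(\bF')$ or $\mathrm{PGL}_2(\bF')$ for a finite field $\bF'$, or $A_5$ with $\ell=3$, or dihedral with $\ell=2$. For $\ell\le3$ the order of $\gamma_0$ excludes $A_5$ and $\#\bF'\le3$. For $\ell=2$ the group is generated by two elements of odd order, so it is not dihedral. Thus the monodromy group contains a perfect group $\SL_2(\bF')$. This remains true after the cyclic pullback $t=t_*u^k$.

Let $M$ be the Galois closure of $F(\zeta_{2\ell})$. Over $M$ the conjugates of $u$ are independent coordinates on the Weil restriction. By Hilbert irreducibility, for $u$ outside a thin set the image of $G_M$ in the product of the conjugates of $\ov V_\ell$ contains a product of such groups $\SL_2$. This gives genericity. For rational $t$ it suffices in the same way to find one element of the geometric fundamental group with distinct eigenvalues in all conjugates. If $\bar\alpha\bar\beta\ne1$ take $\gamma_0$. Otherwise $\bar\alpha=\bar\beta$ is quadratic and all the conjugates coincide.

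In both cases the image of $G_{F(\zeta_{\ell^\infty})}$ contains the perfect group $\SL_2(\bF')$. By Dickson's classification again, it has no quotient of order $\ell$.
\end{proof}

\subsection{Reduction types}
\begin{lemma}\label{reduction}
Let $v$ be a finite place of $F$.
\begin{enumerate}[(1)]
\item If $t$ is sufficiently close to $1$ at $v$, then $V$ is multiplicative at $v$.
\item If $v\nmid m$ and $\alpha\ne\beta^{\pm1}$, then $V$ is multiplicative at $v$ if and only if $|t-1|_v<1$.
\item Let $v\mid p$ and $|t|_v=1$. Let $\beta$ have order $p$ and $\alpha$ have order $n$ prime to $p$. Put $y=(t-1)/(\zeta_p-1)^p$. Then $V$ is multiplicative at $v$ if and only if $|y|_v<1$. If $|y|_v>1$, then $V_p$ has type \textup{(n)}. If $|y|_v=1$ and the residue of $y$ avoids a certain finite subset of $\ov\bF_p$, then $V_p$ has type \textup{(o)}.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a cyclic cover of $\bP^1$ over a discretely valued field, of degree prime to the residue characteristic. After a finite extension it has a semistable model which is an admissible cover of the stable model of $\bP^1$ marked at the branch points. For a faithful character of the covering group, the eigenspace in $H^1$ of the dual graph has dimension equal to the number of unramified nodes of the base minus the number of its unramified components. The base is a tree, and an unramified component has at least three nodes, all unramified. So the primitive part of the Jacobian has a toric part if and only if some node separates the branch points into two sets whose local monodromies have product $1$.

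For (2), the only such partition is $\{1,t\},\{0,\infty\}$. For (1), the criterion over $F((t-1))$ shows that $J$ degenerates to a torus at $t=1$. After a finite cover of the $t$-line, our curves extend to a family of stable curves. Fibres which are $v$-adically close to a fibre over $t=1$ have the same stable reduction as that fibre, so the torus persists.

For (3), put $z^p=(x-t)/(x-1)$. Our curve becomes the tame cover
$$Y^n=\frac{z^p-t}{z^p-1}$$
of the $z$-line, and $J$ is its primitive part. The zeros of the right side lie in distinct residue classes of a closed disc of radius $|\zeta_p-1|_v$. So do the poles.

If $|y|_v<1$, the zeros and poles collide in pairs, and $V$ is multiplicative. If $|y|_v>1$, the two discs are disjoint. The reduction then consists of the two curves $Y^n=(w^p-w)^{\pm1}$, meeting in one point. They have $p$-rank zero by the Deuring--Shafarevich formula, which gives type (n).

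If $|y|_v=1$, the substitution $z=1+(\zeta_p-1)w$ gives good reduction
$$Y^n=\frac{w^p-w-\bar y}{w^p-w}.$$
Over $\ov\bF_p((\bar y))$ the criterion shows that the primitive part of this family degenerates to a torus. So it is generically ordinary, hence ordinary for all but finitely many $\bar y$.
\end{proof}

\subsection{The congruence}
\begin{thm}\label{seed}
Let $p$ be odd, $F$ a CM field containing $\mu_{np}$, and $\chi:G_F\to\ov\bF_p^\times$ a character of order $n$ such that $1\oplus\chi$ is generic. Prescribe a type at each $v\mid p$. There are a solvable extension $F'/F$ and a modular, strongly irreducible $\rho_0:G_{F'}\to\GL_2(\Qp)$, pure at every finite place, of weight two and of the prescribed types, such that $\rb_0=1\oplus\chi|_{G_{F'}}$ and $\rb_0$ is generic.
\end{thm}

\begin{proof}
Choose a prime $r\ge7$, prime to $np$ and unramified in the Galois closure of $F(\chi)$, and adjoin $\zeta_r$ to $F$. This preserves genericity. Put $m=\operatorname{lcm}(2,n)pr$, and choose characters $\varepsilon,\alpha_0,\alpha_1,\beta$ of $\mu_m$ of orders $2,n,r,p$. By Kummer theory $\chi$ is the reduction of $\alpha_0[t_0]$ for some $t_0\in F^\times$. We write $\equiv_\ell$ for a congruence from Lemma \ref{residual}(1). The complement of a thin set satisfies weak approximation \cite[\S3.5]{Se}.

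\emph{A rational parameter.} Choose $t_1\in\bQ$ close to $1$ at the primes dividing $m$, and consider
$$V(\varepsilon,\varepsilon,t_1)\equiv_rV(\varepsilon\alpha_1,\varepsilon,t_1)\equiv_pV(\varepsilon\alpha_1,\varepsilon\beta,t_1)\equiv_2V(\alpha_1,\beta,t_1).$$
The first term belongs to the Legendre curve $Y^2=x(x-1)(x-t_1)$. Avoiding a thin set, we may assume that its $3$-torsion is absolutely irreducible over $F(\zeta_3)$. It is then modular over $F^+$ by \cite[Theorem 3]{FLS}, and so over $F$. We may also assume that the three residual representations satisfy Assumption \ref{ass}, by Lemma \ref{residual}(2), and that $t_1$ is not a $p$th power in the Galois closure of $F$.

All four systems are multiplicative at the places dividing $m$. By Lemma \ref{reduction}(2), the last two are multiplicative at the same places. So Theorem \ref{lift} applies to each link, and $V(\alpha_1,\beta,t_1)$ is modular. Its reduction modulo $r$ is $1\oplus\bar\beta[t_1]$. This has image of order prime to $r$, and it is generic: take a prime split completely in $F$ modulo which $t_1$ is not a $p$th power.

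\emph{Changing the parameter.} Since $(n,p)=1$, there is $t_*\in F^\times$ congruent to $t_0$ modulo $n$th powers and to $t_1$ modulo $p$th powers. For $v\mid p$, use Lemma \ref{reduction}(3) to choose a unit $t_v\in\ov F_v$ near which $V_p(\alpha_0,\beta,\cdot)$ has the prescribed type. For $v\mid2nr$ put $t_v=1$.

Pass to a solvable extension $F'$, over which $1\oplus\chi$ and $1\oplus\bar\beta[t_1]$ remain generic, such that each $t_v/t_*$ is an $np$th power in the completions above $v$. Choose $t=t_*u^{np}\in F'$ close to $t_v$ at all these places. Let $\ell_1,\dots,\ell_k$ be the primes dividing $n$. Multiplying successively by the $\ell_i$-parts of $\alpha_0$ gives a chain
$$V(\alpha_1,\beta,t_1)\equiv_rV(\alpha_1,\beta,t)\equiv_{\ell_1}\dots\equiv_{\ell_k}V(\alpha_0\alpha_1,\beta,t)\equiv_rV(\alpha_0,\beta,t).$$
The first congruence holds because $\beta[t]=\beta[t_1]$, and we have checked Assumption \ref{ass} for it. For the others the assumption holds by Lemma \ref{residual}(2), if $u$ avoids a thin set.

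All the systems are multiplicative above $2nr$. If some $\ell_i$ is $2$, the two sides of that link are multiplicative at the same places: use Lemma \ref{reduction}(2) for $v\nmid m$ and Lemma \ref{reduction}(3) for $v\mid p$. So Theorem \ref{lift} applies to each link, and $\rho_0=V_p(\alpha_0,\beta,t)$ is modular. It has the prescribed types, and $\rb_0=1\oplus\bar\alpha_0[t]=1\oplus\chi$.
\end{proof}

\section{Main result}\label{sec:main}

\begin{thm}\label{main}
Let $F$ be an imaginary quadratic field, $p$ an odd prime, and $\rho:G_F\to\GL_2(\Qp)$ a continuous irreducible representation, unramified at all but finitely many places. Suppose that:
\begin{enumerate}[(1)]
\item the semi-simplified reduction of $\rho$ is $\chi_1\oplus\chi_2$, with $\chi_2/\chi_1$ non-trivial on $G_{F(\zeta_p)}$;
\item for each $v\mid p$, the representation $\rho|_{G_v}$ is de Rham, and either has Hodge--Tate weights $\{0,1\}$ at every embedding or is ordinary with distinct weights at every embedding.
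\end{enumerate}
Then $\rho\cong r_\iota(\pi)$ for a regular algebraic cuspidal automorphic representation $\pi$ of $\GL_2(\mathbf A_F)$.
\end{thm}

\begin{thm}\label{mainCM}
The same holds over any CM field $F$, provided that $\rb$ is generic over $F(\zeta_{np})$, where $n$ is the order of $\chi_2/\chi_1$ on $G_{F(\zeta_p)}$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{mainCM}]
Since its Hodge--Tate weights are distinct, $\rho$ has infinite projective image. If it is not strongly irreducible, it is therefore induced from a de Rham character of a quadratic extension, and automorphic induction gives the result.

Otherwise we may replace $F$ by $F(\zeta_{np})$ and twist by a character of finite order so that $\rb=1\oplus\chi$. Apply Theorem \ref{seed} with the types of $\rho$. The image of $\rb$ has order prime to $p$, so Assumption \ref{ass} holds over $F'$. By Theorem \ref{lift}, $\rho|_{G_{F'}}$ is modular. Solvable descent completes the proof.
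\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\chi=\chi_2/\chi_1$, let $n>1$ be its order on $G_{F(\zeta_p)}$, and let $M=F(\zeta_{np})$. Since $[M:F(\zeta_p)]\le\varphi(n)<n$, the character $\chi$ is non-trivial on $G_M$. The field $M$ is Galois over $\bQ$, and the conjugates of $\chi|_{G_M}$ are the restrictions of $\chi$ and $\chi^c$. No group is the union of two proper subgroups, so some $\sigma\in G_M$ has $\chi(\sigma)\ne1$ and $\chi^c(\sigma)\ne1$. By the Chebotarev theorem $\rb$ is generic over $M$, and Theorem \ref{mainCM} applies.
\end{proof}

\begin{cor}
In Theorem \ref{main}, the difference of the two Hodge--Tate weights of $\rho$ is the same at both embeddings of $F$. In particular there is no such ordinary $\rho$ of non-parallel weight.
\end{cor}

\begin{proof}
The representation $\pi$ is cuspidal, so this is Clozel's purity lemma \cite[Lemme 4.9]{Cl}.
\end{proof}

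\begin{rem}\label{compare}
In \cite[Theorems 8.2 and 8.5]{BK15} the prime $p>3$ is unramified in $F$, and $\chi$ is the reduction of a crystalline character $\Psi$ with weights $1$ and $-1$. The representation $\rho$ is crystalline in the Fontaine--Laffaille sense, so it has the weights of $1\oplus\Psi$. A twist of $\rho$ by an algebraic Hecke character then has weight two.

Let $\omega$ be the mod $p$ cyclotomic character. If $p$ splits, $\chi$ restricts to $\omega$ and $\omega^{-1}$ on the two inertia groups above $p$. If $p$ is inert, it has order $p+1$ on inertia. In neither case is $\chi$ a power of $\omega$. So Theorem \ref{main} gives the conclusion of both theorems without any of their remaining hypotheses.
\end{rem}

\end{document}
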